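\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\vr}{\widehat{\rho}}
\newcommand{\tf}{\tilde{f}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Def}{\operatorname{def}}

\begin{document}

\title[Homological eigenvalues and stretch factors]{Homological eigenvalues and stretch factors of free group automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Work on a question of McMullen has shown that an exponentially growing automorphism of a free group has an eigenvalue off the unit circle on the homology of some finite index subgroup. In this paper we bound such eigenvalues from below. For every automorphism with stretch factor $\lambda$, the supremum of their moduli is at least $\sqrt{\lambda}$. For fully irreducible automorphisms we also determine when the supremum equals $\lambda$. The main tool is the separability of quasiconvex subgroups in cubulated hyperbolic groups, due to Agol and Haglund-Wise.
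\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

An automorphism of a free group acts linearly on the homology of each invariant subgroup of finite index. These actions are easy to compute, and one would like to know how much of the dynamics of the automorphism they retain.

Let $F$ be a finitely generated free group and let $\varphi\in\Aut(F)$. The \emph{stretch factor} and the \emph{virtual spectral radius} of $\varphi$ are
$$ \lambda(\varphi)=\sup_{g\in F}\ \limsup_{n\to\infty}\|\varphi^n(g)\|^{1/n}
\quad\text{and}\quad
\vr(\varphi)=\sup_K \rho\big(\varphi_*|H_1(K;\CC)\big). $$
Here $\|\cdot\|$ is cyclically reduced length, $\rho$ is the spectral radius, and $K$ ranges over the $\varphi$-invariant subgroups of finite index. One always has $1\le \vr(\varphi)\le\lambda(\varphi)$.

These numbers were first compared for surfaces. McMullen (\cite{McM}) showed that $\vr<\lambda$ for a pseudo-Anosov map with an interior singularity of odd order, and asked whether $\vr>1$ always holds (see also \cite{Kob}). Liu (\cite{Liu}) and, for surfaces with boundary, Hadari (\cite{Had}) proved that it does. Hadari also proved $\vr(\varphi)>1$ for fully irreducible automorphisms of free groups, and this was recently extended to all exponentially growing automorphisms in \cite[Section 6]{BW}.

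These theorems are qualitative. They leave open the possibility that $\log\vr(\varphi)$ is an arbitrarily small fraction of $\log\lambda(\varphi)$. We show that the fraction is at least one half, in every rank and with no irreducibility assumption.

\subsection*{Main Result} {\em Every automorphism $\varphi$ of a nontrivial finitely generated free group satisfies
$$ \sqrt{\lambda(\varphi)}\ \le\ \vr(\varphi)\ \le\ \lambda(\varphi). $$
If $\varphi$ is fully irreducible and exponentially growing, the second inequality is an equality exactly when the Whitehead graphs of a train track representative are bipartite.}
\smallskip

The two assertions are Theorems~\ref{thm:main} and~\ref{thm:gap}. The second is an analogue of McMullen's gap theorem. Without passing to covers, equality of the homological and geometric stretch factors was characterized by Dowdall-Gupta-Taylor (\cite{DGT}) in terms of orientability. We do not determine whether the exponent $1/2$ is best possible.

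Let us outline the proof of the lower bound. The action of a train track map on the chains of a cover is a signed count of paths in a finite directed graph, and the difficulty is that the signs cancel. We avoid cancellation in three steps.
\begin{itemize}
\item[(1)] We map the paths into a cubulated hyperbolic quotient of the mapping torus group, in such a way that distinct loops remain distinct.
\item[(2)] Out of about $\lambda^{2n}$ loops of length about $2n$, we select about $\lambda^n$ that have the same sign and generate a free quasiconvex subgroup.
\item[(3)] We construct a cohomology class on a finite cover that vanishes on the concatenations of the selected loops and is positive on every other directed loop at the base point.
\end{itemize}
Averaging over the characters defined by this class then leaves a sum in which all terms have the same sign.

Isolating part of a dynamical system by an extremal cohomology class goes back to Fried's homology directions (\cite{Fri}), and it is central to both \cite{Had} and \cite{Liu}. Our use of signed transition graphs and of averaging over characters follows Hadari. The use of quasiconvex subgroups and virtual specialness in this problem is due to Liu. The new point is that the isolated part can be prescribed in advance, and can be made to carry almost half of the entropy.

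In Section~\ref{sec:tt} we reduce to train track maps and express homological eigenvalues through transition graphs. Section~\ref{sec:fill} carries out step (1). Section~\ref{sec:cube} carries out steps (2) and (3) and proves the lower bound. In Section~\ref{sec:gap} we study equality in the upper bound and give an example.

\subsection*{Notation} For a homotopy equivalence $f$ of a finite connected graph, $\vr(f)$ denotes the virtual spectral radius of the induced outer automorphism. A direction is an oriented edge, and a turn is a pair of directions with the same initial vertex. In a group with a word metric, $|g|$ is the length of $g$, $d(x,y)=|x^{-1}y|$, and $\cN_D(Z)$ is the closed $D$-neighborhood of a subset $Z$. The Gromov product is $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$, and we omit $w$ when $w=1$.

\section{Train track maps and finite covers}
\label{sec:tt}

\subsection{The virtual spectral radius}

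We begin with some formal properties.

\begin{lemma}
\label{lem:formal}
Let $\varphi\in\Aut(F)$ with $F$ nontrivial.
\begin{itemize}
\item[{\rm(1)}] The supremum defining $\vr(\varphi)$ can be taken over characteristic subgroups. It depends only on the outer class of $\varphi$, and $\vr(\varphi^k)=\vr(\varphi)^k$ for $k\ge1$.
\item[{\rm(2)}] Suppose $\varphi'$ is the automorphism induced by $\varphi$ on an invariant subgroup of finite index, on a free quotient, or on an invariant free factor. Then $\vr(\varphi')\le\vr(\varphi)$.
\item[{\rm(3)}] We have $1\le\vr(\varphi)\le\lambda(\varphi)$.
\end{itemize}
\end{lemma}

\begin{proof}
If $K'\le K$ are invariant of finite index, then $H_1(K';\CC)\to H_1(K;\CC)$ is onto, so the spectral radius for $K'$ is at least that for $K$. Every finite index subgroup contains a characteristic one of finite index. This gives the first claim of (1) and the formula for powers. If $K$ is characteristic and $\varphi'$ differs from $\varphi$ by an inner automorphism, then for some $k\ge1$ the automorphisms $\varphi'^k$ and $\varphi^k$ differ by conjugation by an element of $K$, because $(F/K)\rtimes\Aut(F/K)$ is finite. They then agree on $H_1(K;\CC)$.

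In (2) the first case is clear, and the second follows by taking preimages of subgroups. Let $A$ be an invariant free factor and let $A_0\le A$ be invariant of finite index. Choose a characteristic subgroup $K\le F$ of finite index inside the preimage of $A_0$ under a retraction $F\to A$. Then $K\cap A$ lies in $A_0$. By the Kurosh theorem it is a free factor of $K$, so its homology embeds equivariantly in $H_1(K;\CC)$.

For (3), the action on $H_1(K;\ZZ)$ has determinant $\pm1$. If $K$ is characteristic, the norm of the homology class of $g\in K$ is at most a constant times $\|g\|$, since conjugation acts on homology through the finite group $F/K$.
\end{proof}

A free factor that is mapped into itself by an automorphism is mapped onto itself, as its image is a free factor of the same rank. Hence the restriction of a homotopy equivalence $f$ to a connected invariant subgraph is again a homotopy equivalence, with virtual spectral radius at most $\vr(f)$.

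\subsection{Primitive train track maps}

A \emph{train track map} is a homotopy equivalence $f\colon X\to X$ of a finite connected graph that sends vertices to vertices, such that $f^n(e)$ is a nontrivial reduced edge path for every edge $e$ and every $n\ge1$. Its transition matrix counts how often $f(e)$ crosses $e'$, in either direction. We call $f$ \emph{primitive} if this matrix has a positive power and its Perron-Frobenius eigenvalue is greater than one. We refer to that number as the eigenvalue of $f$.

Not every automorphism is represented by such a map. The next result shows that this does not matter for our purpose.

\begin{proposition}
\label{prop:reduce}
Suppose $\lambda(\varphi)>1$. Then there are $k\ge1$ and a primitive train track map $f$ with eigenvalue at least $\lambda(\varphi)^k$ and with $\vr(f)\le\vr(\varphi)^k$.
\end{proposition}

\begin{proof}
By \cite[Theorem 5.12]{BH} the outer class of $\varphi$ has a relative train track representative $f\colon X\to X$. Its transition matrix is block triangular, so some exponentially growing stratum has eigenvalue $\lambda\ge\lambda(\varphi)$. We use the following property of this stratum (\cite[Lemma 5.8]{BH}): if $e$ is one of its edges, then no edge of the stratum is cancelled when $f^n(e)$ is tightened.

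By Lemma~\ref{lem:formal} we may replace $f$, $\varphi$ and $\lambda$ by a common power. The stratum then splits into blocks with primitive transition matrices. Let $E$ be one of them. Its edges lie in a single component of the union of $E$ with the lower strata, because some path $f^n(e)$ crosses all of them. Restrict $f$ to this component. We may thus assume that $X=Y\cup E$, where $Y$ is an invariant subgraph containing all vertices and no edge of $E$. We keep the notation $F=\pi_1(X)$.

In the universal cover of $X$, collapse each component of the preimage of $Y$. We obtain a tree $T$ on whose oriented edges $F$ acts freely and without inversions. A lift of $f$ induces $\tf\colon T\to T$ with $\tf(gx)=\varphi(g)\tf(x)$, where $\varphi$ now denotes the corresponding automorphism of $F$. The property above says that every $\tf^n(e)$ is a nontrivial reduced path in $T$.

For a direction $d$ of $T$, let $Dd$ be the first direction of $\tf(d)$. The turns crossed by the paths $\tf(e)$ form finitely many $F$-orbits. The turns crossed by the paths $\tf^n(e)$ are their images under the iterates of $D$, and these are nondegenerate. Choose a representative $\tau=\{d,d'\}$ of each of these finitely many orbits. If $D^jd$ and $D^jd'$ lie in one $F$-orbit for some $j\ge0$, take the least such $j$ and write $D^jd'=g_\tau D^jd$. Then $g_\tau\ne1$, and
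$$ D^{j+i}d'=\varphi^i(g_\tau)\,D^{j+i}d \quad\text{for all } i\ge0. $$
Choose a characteristic subgroup $K\le F$ of finite index that contains no $g_\tau$. Then the two directions of a turn crossed by some $\tf^n(e)$ never lie in one $K$-orbit.

It follows that $\tf$ descends to a map $f'$ of the finite graph $X'=K\backslash T$, and that every $f'^n(e)$ is reduced. The group $\pi_1(X')$ is the quotient of $K$ by the subgroup generated by its vertex stabilizers. The endomorphism induced by $f'$ is the one induced by $\varphi|_K$, so it is surjective. Since free groups of finite rank are Hopfian, it is an automorphism. Thus $f'$ is a train track map, and $\vr(f')\le\vr(f)$ by Lemma~\ref{lem:formal}.

The length of $f'^n(e)$ has exponential growth rate $\lambda$ for every edge $e$. Hence a minimal nonempty invariant set of edges of $X'$ has an irreducible transition matrix with eigenvalue $\lambda$. Pass to a power once more and restrict to a primitive block, which spans a connected invariant subgraph. This gives the required map.
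\end{proof}

\subsection{Signed transition graphs}
\label{ss:signed}

Let $f\colon X\to X$ be a primitive train track map. Let $F$ be the deck group of the universal cover $\widetilde X$, and choose a lift $\tf$ with $\tf(gx)=\varphi(g)\tf(x)$. The mapping torus group is
$$ G=\langle F,t \mid t^{-1}gt=\varphi(g) \text{ for } g\in F\rangle. $$
Let $\chi\colon G\to\ZZ$ be the homomorphism with $\chi(F)=0$ and $\chi(t)=1$.

Fix an oriented lift $e_i$ of each edge of $X$. The \emph{transition graph} $\Delta$ is the following labeled directed graph.
\begin{itemize}
\item Its vertices are the indices $i$.
\item It has one arrow $\alpha$ from $i$ to $j$ for each edge $g_\alpha e_j$ crossed by $\tf(e_i)$.
\item The \emph{sign} $\varepsilon(\alpha)=\pm1$ records the direction of this crossing.
\item The \emph{label} of $\alpha$ is $s(\alpha)=tg_\alpha\in G$.
\end{itemize}
Signs and labels extend multiplicatively to directed paths. For $w=\alpha_1\cdots\alpha_n$ we have $s(w)=t^ng(w)$, where
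$$ g(w)=\varphi^{n-1}(g_{\alpha_1})\,\varphi^{n-2}(g_{\alpha_2})\cdots g_{\alpha_n}. $$
By induction, the directed paths $w$ of length $n$ from $i$ to $j$ correspond to the crossings of translates of $e_j$ by $\tf^n(e_i)$. The path $w$ gives a crossing of $g(w)e_j$ with sign $\varepsilon(w)$. Since $\tf^n(e_i)$ is an embedded arc, distinct such paths give distinct edges.

For a finite dimensional unitary representation $\pi$ of $G$, let $B_\pi$ be the block matrix whose $(i,j)$ block is
\begin{equation}
\label{eq:B}
\sum_{\alpha\colon i\to j}\varepsilon(\alpha)\,\pi(s(\alpha)).
\end{equation}

\begin{lemma}
\label{lem:homology}
If $\pi$ has finite image, then $\rho(B_\pi)\le\vr(f)$.
\end{lemma}

\begin{proof}
The subgroup $K=F\cap\ker\pi$ is normal, invariant and of finite index in $F$. Let $f_K$ be the map induced by $\tf$ on $X_K=K\backslash\widetilde X$. The coefficient of the edge $Kge_j$ in the chain $f_K^n(Ke_i)$ is the sum of $\varepsilon(w)$ over the paths $w$ of length $n$ from $i$ to $j$ with $g(w)\in Kg$. The $(i,j)$ block of $B_\pi^n$ equals $\pi(t)^n\sum_w\varepsilon(w)\pi(g(w))$, so its norm is at most the $\ell^1$-norm of that chain. Therefore $\rho(B_\pi)$ is at most the spectral radius of $f_K$ on $C_1(X_K;\CC)$.

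The quotient $C_1/H_1$ embeds equivariantly in $C_0$, where $f_K$ has spectral radius one. Hence the spectral radii on $C_1$ and on $H_1$ agree, and the claim follows.
\end{proof}

\section{Hyperbolic quotients of mapping tori}
\label{sec:fill}

\subsection{Fillings and cubulations}

The group $G$ need not be hyperbolic, so we will replace it by a quotient. We call a group \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. We use the following known results.

\begin{itemize}
\item[(A)] After replacing $\varphi$ by a power, there is a finite, possibly empty, malnormal family of finitely generated subgroups $A_i\le F$ whose conjugacy classes of elements grow polynomially, and there are elements $t_i\in tF$ normalizing $A_i$, such that $G$ is hyperbolic relative to the subgroups $P_i=A_i\rtimes\langle t_i\rangle$ (\cite[Proposition 1.4]{Lev}, \cite{DL}, \cite{Gho}; the relative hyperbolicity was first announced by Gautero-Lustig). Moreover $F$ is hyperbolic relative to the $A_i$ (\cite[Theorem 7.11]{Bow}).

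\item[(B)] Suppose a group is hyperbolic relative to subgroups $P_i$, and $N_i\lhd P_i$ avoid a certain finite set of nontrivial elements. Then its quotient by the normal closure of the $N_i$ is hyperbolic relative to the $P_i/N_i$. It is hyperbolic if the $P_i/N_i$ are (\cite[Theorem 1.1 and Corollary 1.2]{Osi}).

\item[(C)] If a semidirect product $L\rtimes\ZZ$ is hyperbolic and $L$ is hyperbolic, possibly with torsion, then $L\rtimes\ZZ$ is cubulated (\cite{DKM}). The case of free $L$ is due to Hagen-Wise (\cite{HaW}).

\item[(D)] Let $\Theta$ be a finite graph, possibly disconnected, immersed in a rose with fundamental group $F$. Let $N\lhd F$ be normally generated by the words read on closed paths of $\Theta$. A \emph{piece} is a reduced word read on two paths of $\Theta$ that are not related by a label preserving automorphism of $\Theta$. Suppose all pieces are shorter than one sixth of the girth of $\Theta$. Then every nontrivial cyclically reduced word in $N$ has a cyclic permutation that contains more than half of the word read on some simple closed path of $\Theta$. This is Greendlinger's lemma (\cite[Chapter V]{LS}), applied to the graphical small cancellation diagrams of \cite[Section 2]{Gru}.
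\end{itemize}

\subsection{A quotient that distinguishes directed loops}

\begin{proposition}
\label{prop:fill}
Let $f$ be a primitive train track map. After replacing $f$ by a power, there is a normal subgroup $N\lhd G$, contained in $F$, with the following properties.
\begin{itemize}
\item[{\rm(1)}] The group $G/N$ is hyperbolic and cubulated.
\item[{\rm(2)}] Distinct directed loops at a given vertex of $\Delta$ have distinct labels in $G/N$.
\end{itemize}
\end{proposition}

\begin{proof}
Pass to a power as in (A). Choose a maximal tree in $X$, which determines a basis of $F$. For a large number $M$, let $K\le F$ be a characteristic subgroup of finite index whose nontrivial elements all have length at least $M$. Put $N_i=A_i\cap K$, which is normal in $P_i$, and let $N$ be the normal closure of the $N_i$ in $F$. Since $t_i$ normalizes $N_i$, this is also their normal closure in $G$.

The groups $A_i/N_i$ are finite and the groups $P_i/N_i$ are virtually cyclic. By (B), both $F/N$ and $G/N=(F/N)\rtimes\ZZ$ are hyperbolic for large $M$. Now (C) gives (1).

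For (2), call a path in $X$ \emph{legal} if all its iterates are reduced. Give $X$ the metric in which $f$ stretches legal paths by the eigenvalue $\lambda$. By bounded cancellation there is a constant $b$ such that, if a reduced circuit contains a legal path of length $x$, then its tightened image contains a legal path of length at least $\lambda x-2b$. If $x>2b/(\lambda-1)$, the circuit therefore grows exponentially (see \cite[Section 1]{BFH}). Hence there is a number $M_0$, independent of $M$, such that no reduced circuit representing an element of some $A_i$ contains a legal path with more than $M_0$ edges.

Let $C_i$ be the Stallings core of $A_i$ over the rose, without base point. Let $\Theta$ be the disjoint union of the regular covers of the $C_i$ defined by the $N_i$. Its closed paths normally generate $N$, and its girth is at least $M$. By malnormality, the non-diagonal components of the fiber product of $\bigsqcup C_i$ with itself are finite trees. So a sufficiently long reduced word is read on at most one path of $\bigsqcup C_i$, and any two lifts of that path to $\Theta$ differ by a deck transformation. The length of pieces is thus bounded independently of $M$, and (D) applies for large $M$. Consequently every nontrivial reduced word in $N$ shares a subword of length at least $M/4$ with a cyclically reduced word that is conjugate into some $A_i$.

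Suppose now that $w\ne w'$ are directed loops at a vertex $j$ with the same label in $G/N$. They have the same length $n$, since $\chi$ factors through $G/N$. Then $g(w)e_j$ and $g(w')e_j$ are distinct edges of the arc $\tf^n(e_j)$ in one $N$-orbit. A subarc joining two corresponding endpoints projects to a closed legal path $\sigma$ in $X$ that represents a nontrivial element of $N$. The edges of $\sigma$ outside the maximal tree spell a reduced word for this element. A reduced path between two successive such edges is determined by them. By the previous paragraph, $\sigma$ therefore shares a subpath of at least $M/4$ edges with a reduced circuit representing an element of some $A_i$. This is impossible when $M>4M_0$.
\end{proof}

\section{Directed graphs over cubulated hyperbolic groups}
\label{sec:cube}

\subsection{Positive elements and chains}
\label{ss:setting}

In this section we work with the following data.
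\begin{itemize}
\item A cubulated hyperbolic group $G$ and a homomorphism $\chi\colon G\to\ZZ$.
\item A finite directed graph $\Delta$ whose adjacency matrix is primitive with eigenvalue $\lambda>1$.
\item For each arrow $\alpha$, a sign $\varepsilon(\alpha)$ and a label $s(\alpha)\in G$ with $\chi(s(\alpha))=1$.
\item A vertex $v$ such that distinct directed loops at $v$ have distinct labels.
\end{itemize}
By a \emph{loop} we always mean a directed loop at $v$, and we identify it with its label. The matrices $B_\pi$ are defined by~\eqref{eq:B}.

By Agol (\cite[Theorem 1.1 and Corollary 1.2]{Agol}) and Haglund-Wise (\cite{HW}), every quasiconvex subgroup of $G$ is separable, that is, an intersection of subgroups of finite index. In particular $G$ is residually finite. Recall that a finitely generated subgroup of $G$ is quasiconvex if and only if it is undistorted.

Choose a finite generating set that contains all $s(\alpha)$ and on which $|\chi|\le1$. Then the \emph{defect}
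$$ \Def(g)=|g|-\chi(g) $$
is subadditive and satisfies $0\le\Def(g)\le2|g|$. We call $g$ \emph{positive} if $\Def(g)=0$. Every loop is positive, and so is a product of positive elements. Along a geodesic from $1$ to a positive element, $\chi$ increases by one at each step.

Fix $\delta\ge1$ such that $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$ for all $x,y,z,w\in G$. For $C\ge0$, a sequence $x_0,\dots,x_r$ in $G$ with $r\ge1$ is a \emph{$C$-chain} if
$$ d(x_{j-1},x_j)\ge10(C+\delta)\quad (1\le j\le r), \qquad (x_{j-1}|x_{j+1})_{x_j}\le C\quad(0<j<r). $$
We need the following standard local-to-global estimate.

\begin{lemma}
\label{lem:chain}
In a $C$-chain we have $(x_i|x_k)_{x_j}\le C+2\delta$ for $i\le j\le k$. Consequently,
\begin{align}
d(x_0,x_r)&\ge\sum_{j=1}^r d(x_{j-1},x_j)-2(r-1)(C+2\delta)\ge\frac12\sum_{j=1}^r d(x_{j-1},x_j),\label{eq:length}\\
(x_1|x_r)_{x_0}&\ge d(x_0,x_1)-C-2\delta.\label{eq:start}
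\end{align}
\end{lemma}

\begin{proof}
We first show by induction on $j\ge i$ that $(x_i|x_{j+1})_{x_j}\le C+\delta$. This is trivial for $j=i$. For $j>i$, the inductive hypothesis gives
$$ (x_i|x_{j-1})_{x_j}=d(x_{j-1},x_j)-(x_i|x_j)_{x_{j-1}}>C+\delta, $$
and the claim follows from hyperbolicity and $(x_{j-1}|x_{j+1})_{x_j}\le C$. Reversing the chain, we get $(x_j|x_k)_{x_{j+1}}\le C+\delta$ for $k>j$, so $(x_{j+1}|x_k)_{x_j}>C+2\delta$. Hyperbolicity now gives $(x_i|x_k)_{x_j}\le C+2\delta$. The displayed inequalities follow from the definition of the Gromov product.
\end{proof}

\subsection{A wall crossed by a loop}

The cube complex enters the construction through a single hyperplane.

\begin{lemma}
\label{lem:wall}
There are a quasiconvex subgroup $J\le G$, a subset $V\subset G$ with $JV=V$, a loop $u$, and constants $C,D\ge0$ with the following properties, where
$$ U^{\pm}=\{g\in G : (g|u^{\pm1})\ge|u|-2\delta\}. $$
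\begin{itemize}
\item[{\rm(1)}] Every edge of the Cayley graph joining $V$ to its complement has both endpoints in $\cN_D(J)$.
\item[{\rm(2)}] We have $(j|g)\le C$ for all $j\in J$ and $g\in U^+\cup U^-$.
\item[{\rm(3)}] We have $U^+\subset V$ and $U^-\cap V=\emptyset$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z$ be a loop of positive length. It has infinite order because $\chi(z)>0$. After subdividing the cube complex, $G$ acts without inverting hyperplanes and $z$ translates along a combinatorial geodesic (\cite{Hag}). Let $o$ be a vertex of this axis and let $W$ be the hyperplane dual to one of its edges. The axis crosses $W$ exactly once. Let $W^+$ be the half-space containing its forward end, and put
$$ J=\operatorname{Stab}(W),\qquad V=\{g\in G: go\in W^+\}. $$
The group $J$ preserves $V$. It acts cocompactly on the convex set $W$, so it is quasiconvex. If $W$ separates $go$ from $gso$ for a generator $s$, then $g^{-1}W$ is one of the finitely many hyperplanes separating $o$ from $so$. Thus $g$ lies in one of finitely many cosets $Jg'$, which gives (1).

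No nontrivial power of $z$ lies in $J$, since the axis crosses $W$ only once. It follows that the numbers $(j|z^k)$, for $j\in J$ and $k\in\ZZ$, have an upper bound $C_0$. Indeed, the powers of $z$ lie in order on a geodesic of the Cayley graph. If the products were unbounded, quasiconvexity would put all positive or all negative powers of $z$ in a bounded neighborhood of $J$. Two of them would then lie in one coset $Jg'$, which is impossible.

Put $C=C_0+\delta$. Let $u$ be a positive power of $z$ with $u\in V$, $u^{-1}\notin V$ and $|u|-2\delta>C+D$. For $g\in U^\pm$ and $j\in J$ we have $C_0\ge\min\{(j|g),(g|u^{\pm1})\}-\delta$, which gives (2). If $d(g,j)\le D$, then $(j|g)\ge|g|-D>C$. Hence $U^\pm$ is disjoint from $\cN_D(J)$. Finally, any vertex $x$ on a geodesic from $g$ to $u^{\pm1}$ satisfies $(x|u^{\pm1})\ge(g|u^{\pm1})$. So this geodesic stays in $U^\pm$, and (3) follows from (1).
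\end{proof}

We fix $J,V,u,C,D$ for the rest of the section. They do not depend on the integer $n$ below.

\subsection{A free subgroup generated by loops}

\begin{proposition}
\label{prop:free}
There is a constant $c>0$ with the following property. For every large $n$, there are $m\ge c\lambda^n$ loops $a_1,\dots,a_m$, all of the same sign and of length $2\ell$ with $\ell=n+|u|$, such that:
\begin{itemize}
\item[{\rm(1)}] They freely generate an undistorted subgroup $H$.
\item[{\rm(2)}] Every nontrivial $h\in H$ satisfies $|h|\ge\ell-4\delta$ and $(h|u^{\pm1})\ge|u|-\delta$, where $\pm1$ is the exponent of the first letter of $h$.
\item[{\rm(3)}] The positive elements of $H$ are exactly the words in the $a_i$ without inverses.
\end{itemize}
\end{proposition}

\begin{proof}
By the Perron-Frobenius theorem, the number of loops of length $n$ is comparable to $\lambda^n$ for large $n$. They are distinct elements of $G$, and balls of radius $30\delta$ have a fixed finite size. We can therefore choose loops $p_1,\dots,p_m$ and $q_1,\dots,q_m$ of length $n$, with $m\ge c\lambda^n$, such that
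$$ |p_i^{-1}p_k|\ge30\delta\quad\text{and}\quad|q_iq_k^{-1}|\ge30\delta\qquad(i\ne k). $$
Put $a_i=up_iq_iu$. After discarding at most half of the indices and adjusting $c$, we may assume that all $a_i$ have the same sign. We also assume $n\ge30\delta$.

Write each letter $x=a_i^{\pm1}$ as a product $x'x''$ of two halves of length $\ell$, namely
$$ a_i=(up_i)(q_iu),\qquad a_i^{-1}=(q_iu)^{-1}(up_i)^{-1}. $$
Since $|x|=2\ell$, we have $(x'^{-1}|x'')=0$. For a nonempty reduced word $h=x_1\cdots x_r$, put
$$ y_0=1,\qquad y_j=x_1\cdots x_{j-1}x_j'\quad(1\le j\le r),\qquad y_{r+1}=h. $$
We claim that this is a $2\delta$-chain. The first and last steps have length $\ell$. The other steps are the elements $x_j''x_{j+1}'$. Such an element has length $2\ell$ if the two letters have the same exponent. Otherwise it has the form $q_iq_k^{-1}$ or $p_i^{-1}p_k$ with $i\ne k$. So every step has length at least $30\delta$.

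Because all halves have the same length, for $1\le j<r$ we have
$$ (x_j''\,|\,x_j''x_{j+1}')=\tfrac12|x_j''x_{j+1}'|\ge15\delta. $$
Thus $(x_j''|y_j^{-1}y_{j+1})\ge15\delta$, and this also holds for $j=r$. In the same way $(x_j'^{-1}|y_j^{-1}y_{j-1})\ge15\delta$. Applying hyperbolicity twice to $(x_j'^{-1}|x_j'')=0$ gives $(y_{j-1}|y_{j+1})_{y_j}\le2\delta$, as claimed.

By~\eqref{eq:length} we have $|h|\ge15\delta r$, which proves (1). By~\eqref{eq:start} we have $|h|\ge(x_1'|h)\ge\ell-4\delta$. Since $(x_1'|u^{\pm1})=|u|$ for the appropriate exponent, hyperbolicity gives (2).

Suppose that $h$ is positive. By Lemma~\ref{lem:chain},
$$ |y_j|+d(y_j,y_{j+1})+d(y_{j+1},h)\le|h|+16\delta \qquad (0\le j\le r). $$
Subtracting $\chi(h)=|h|$ gives $\Def(y_j^{-1}y_{j+1})\le16\delta$. Every step has length at least $30\delta$, so $\chi$ is positive on every step. On the halves of $a_i^{\pm1}$ it takes the value $\pm\ell$. Hence all letters of $h$ have exponent $+1$, which proves (3).
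\end{proof}

\subsection{A cohomology class that isolates the subgroup}

The next proposition is the main step of the proof.

\begin{proposition}
\label{prop:isolate}
For large $n$, there are a finite index subgroup $G'\le G$ containing $H$ and a homomorphism $\psi\colon G'\to\ZZ$ such that $\psi(H)=0$ and $\psi(g)>0$ for every positive element $g\in G'\smallsetminus H$.
\end{proposition}

\begin{proof}
Take $n$ so large that $\ell-4\delta\ge\max\{10(C+\delta),\,|u|+C+2\delta\}$. By residual finiteness there is a finite index subgroup $J'\le J$ whose nontrivial elements have length at least $10(C+\delta)$. Choose $D'$ with $\cN_D(J)\subset\cN_{D'}(J')$. We first construct $\psi$ on the subgroup $Q=\langle H,J'\rangle$ and then extend it.

\smallskip
\emph{Step 1: the subgroup $Q$.} This is a ping-pong argument of the kind used in \cite{Git}. Let $q=g_1\cdots g_r$ be a product whose factors are nontrivial and lie alternately in $H$ and in $J'$. Nontrivial elements of $H$ lie in $U^+\cup U^-$ by Proposition~\ref{prop:free}(2). Hence, by Lemma~\ref{lem:wall}(2), the partial products form a $C$-chain. By~\eqref{eq:length} we have $|q|\ge\frac12\sum|g_i|$. So $Q=H*J'$ is a free product and is undistorted. In particular it is separable.

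If $g_1\in H$, then~\eqref{eq:start} gives $(g_1|q)\ge|u|$. With Proposition~\ref{prop:free}(2) and hyperbolicity, this yields $q\in U^\pm$, according to the exponent of the first letter of $g_1$. By Lemma~\ref{lem:wall}(3), in this case
\begin{equation}
\label{eq:side}
q\in V\iff\text{the first letter of $g_1$ has exponent $+1$.}
\end{equation}

Let $\psi_0\colon Q\to\ZZ$ be the homomorphism that vanishes on $H$ and equals $\chi$ on $J'$. Let $\nu(q)$ be the number of factors of $q$ in $J'$, so that $r-1\le2\nu(q)$. By~\eqref{eq:length},
$$ \sum_{i}\Def(g_i)\le\Def(q)+4(C+2\delta)\nu(q). $$
Therefore
\begin{equation}
\label{eq:psi0}
\psi_0(q)=\sum_{g_i\in J'}\big(|g_i|-\Def(g_i)\big)\ge\nu(q)-\Def(q).
\end{equation}

\smallskip
\emph{Step 2: a cocycle supported near $Q$.} For a subgroup $L\ge J'$ and $x,y\in G$, define
$$ \eta_L(x,y)=\sum_{J'g\,\in\, J'\backslash L}\big(\mathbf 1_V(gy)-\mathbf 1_V(gx)\big). $$
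If $x$ and $y$ are adjacent, a term can be nonzero only when $gx,gy\in\cN_{D'}(J')$. This set is a finite union of cosets $J'g'$, so only finitely many terms are nonzero. It follows that the sum is finite for all $x,y$. The function $\eta_L$ is additive along paths and invariant under left translation by $L$. Hence $g\mapsto\eta_L(1,g)$ is a homomorphism on $L$. Moreover $\eta_Q$ vanishes on an edge unless both endpoints lie in $\cN_{D'}(Q)$.

Represent $J'\backslash Q$ by $1$ and by the elements whose first factor lies in $H$. Right multiplication by $j\in J'$ does not change whether such a representative lies in $V$, by~\eqref{eq:side} and $JV=V$. So $\eta_Q(1,j)=0$. Right multiplication by $a_i$ preserves the first letter of every representative other than $1$ and $a_i^{-1}$. So
$$ \eta_Q(1,a_i)=\big(\mathbf 1_V(a_i)-\mathbf 1_V(1)\big)+\big(\mathbf 1_V(1)-\mathbf 1_V(a_i^{-1})\big)=1. $$
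Since $\chi(a_i)=2\ell$, the function
$$ \theta(x,y)=\chi(x^{-1}y)-2\ell\,\eta_Q(x,y) $$
satisfies $\theta(q,q')=\psi_0(q^{-1}q')$ for $q,q'\in Q$.

We claim that there is a constant $E\ge0$ with
\begin{equation}
\label{eq:loss}
\theta(x,y)\ge-E\quad\text{whenever $x,y\in\cN_{D'}(Q)$ and $x^{-1}y$ is positive.}
\end{equation}
Choose $q,q'\in Q$ within distance $D'$ of $x,y$ respectively. By $Q$-invariance, $\theta(x,q)$ and $\theta(q',y)$ take only finitely many values. Since $\Def(q^{-1}q')\le4D'$, we have $\theta(q,q')\ge-4D'$ by~\eqref{eq:psi0}. Adding the three terms gives~\eqref{eq:loss}.

\smallskip
\emph{Step 3: extension to a subgroup of finite index.} Put $R=2E+2\ell$. As $Q$ is separable, there is a finite index subgroup $G'\ge Q$ such that every element of $G'\smallsetminus Q$ has length greater than $R+2D'$. Call the sets $\cN_{D'}(\gamma Q)$, for $\gamma Q\in G'/Q$, the \emph{zones}. Distinct zones are at distance greater than $R$. Define
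$$ \psi(g)=\chi(g)-2\ell\,\eta_{G'}(1,g),\qquad g\in G'. $$
This is a homomorphism. Grouping the cosets gives
$$ \eta_{G'}(x,y)=\sum_{\gamma Q\in G'/Q}\eta_Q(\gamma^{-1}x,\gamma^{-1}y), $$
and the term indexed by $\gamma Q$ vanishes on every edge not contained in the zone of $\gamma Q$.

Let $g\in G'$ be positive, and take a geodesic from $1$ to $g$. Its endpoints lie in zones. Suppose it passes $r$ times from one zone to a different one. Cut it into $r+1$ segments that begin and end in one zone and meet no other, separated by $r$ connecting segments whose interior vertices lie in no zone. By~\eqref{eq:loss}, each segment of the first kind contributes at least $-E$ to $\psi(g)$. On a connecting segment $\eta_{G'}$ vanishes and $\chi$ increases by more than $R$. If $r\ge1$, it follows that
$$ \psi(g)>rR-(r+1)E\ge0. $$
If $r=0$, then $g\in Q$ and $\psi(g)=\psi_0(g)\ge\nu(g)$ by~\eqref{eq:psi0}. This is positive unless $g\in H$. Finally $|a_i|=2\ell\le R$, so the case $r=0$ applies to $a_i$ and gives $\psi(a_i)=0$.
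\end{proof}

\subsection{The lower bound}

\begin{thm}
\label{thm:graph}
In the setting of Section~\ref{ss:setting}, we have
$$ \sup_\pi\rho(B_\pi)\ge\sqrt\lambda, $$
where $\pi$ ranges over the finite dimensional unitary representations of $G$ with finite image.
\end{thm}

\begin{proof}
Fix a large $n$, and take $m,\ell,H,G',\psi$ as above. For $\zeta$ in the unit circle, let $\pi_\zeta$ be the representation of $G$ induced from the character $g\mapsto\zeta^{\psi(g)}$ of $G'$. These unitary representations depend continuously on $\zeta$, and $\pi_\zeta$ has finite image when $\zeta$ is a root of unity. Write $B_\zeta=B_{\pi_\zeta}$.

The diagonal entry of $\pi_\zeta(g)$ at the trivial coset is $\zeta^{\psi(g)}$ for $g\in G'$ and is zero otherwise. Hence, for every $k\ge1$, one diagonal entry of $B_\zeta^{2k\ell}$ equals
$$ \sum_w\varepsilon(w)\,\zeta^{\psi(w)}, $$
where $w$ ranges over the loops of length $2k\ell$ that lie in $G'$. Its average over the circle is the sum of the signs of those $w$ with $\psi(w)=0$. By Proposition~\ref{prop:isolate}, these are the loops of length $2k\ell$ that lie in $H$. By Proposition~\ref{prop:free}, their labels are the $m^k$ words of length $k$ in the $a_i$ without inverses. A loop is determined by its label, so each such $w$ is the corresponding concatenation of the loops $a_i$. All of them have the same sign, and we conclude that
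$$ \max_{|\zeta|=1}\|B_\zeta^{2k\ell}\|\ge m^k. $$

If $r>\max_\zeta\rho(B_\zeta)$, Cauchy's formula for the resolvent on the circle of radius $r$ bounds $\|B_\zeta^j\|$ by a constant times $r^j$, uniformly in $\zeta$ and $j$. Letting $k\to\infty$, we obtain
$$ \max_{|\zeta|=1}\rho(B_\zeta)\ge m^{1/(2\ell)}\ge(c\lambda^n)^{1/(2n+2|u|)}. $$
The spectral radius is continuous, so this maximum equals the supremum over roots of unity. Since $c$ and $u$ do not depend on $n$, the right side tends to $\sqrt\lambda$ as $n\to\infty$.
\end{proof}

\begin{thm}
\label{thm:main}
Every automorphism $\varphi$ of a nontrivial finitely generated free group satisfies $\sqrt{\lambda(\varphi)}\le\vr(\varphi)\le\lambda(\varphi)$. In particular, for each $r<\sqrt{\lambda(\varphi)}$ there is a characteristic subgroup of finite index on whose first homology $\varphi$ has an eigenvalue of modulus greater than $r$.
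\end{thm}

\begin{proof}
By Lemma~\ref{lem:formal} it remains to prove the lower bound when $\lambda(\varphi)>1$. By Proposition~\ref{prop:reduce} it suffices to show that $\vr(f)\ge\sqrt\lambda$ for a primitive train track map $f$ with eigenvalue $\lambda$. We may replace $f$ by a power. By Proposition~\ref{prop:fill}, the transition graph of $f$, with labels taken in $G/N$, then satisfies the assumptions of Section~\ref{ss:setting}. Representations of $G/N$ with finite image pull back to such representations of the mapping torus group. The bound now follows from Theorem~\ref{thm:graph} and Lemma~\ref{lem:homology}.
\end{proof}

\begin{remark}
The stretch factors of $\varphi$ and $\varphi^{-1}$ differ in general. Applying Theorem~\ref{thm:main} to both and intersecting the subgroups, we find for each $\epsilon>0$ a single characteristic subgroup on whose homology $\varphi$ has one eigenvalue of modulus greater than $\lambda(\varphi)^{1/2}-\epsilon$ and one of modulus less than $\lambda(\varphi^{-1})^{-1/2}+\epsilon$.
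\end{remark}

\section{Whitehead graphs and the upper bound}
\label{sec:gap}

\subsection{A criterion for equality}

Let $f\colon X\to X$ be a primitive train track map. Its eigenvalue $\lambda$ is the stretch factor of the induced automorphism, and every exponentially growing fully irreducible automorphism is represented by such a map (\cite{BH}). A turn is \emph{taken} if some path $f^n(e)$ crosses it. The \emph{Whitehead graph} at a vertex of $X$ has the directions there as vertices and the taken turns as edges. An odd cycle in this graph plays the role of a singularity of odd order in \cite{McM}.

\begin{thm}
\label{thm:gap}
We have $\vr(f)=\lambda$ if and only if all Whitehead graphs of $f$ are bipartite. In that case the value $\lambda$ is attained on a finite cover.
\end{thm}

\begin{proof}
Replacing $f$ by a power does not change the taken turns. So we may assume that each $f(e)$ crosses every edge and every taken turn. Let $l$ and $\omega$ be positive right and left Perron-Frobenius eigenvectors of the transition matrix.

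Let $X'\to X$ be a finite characteristic cover and let $f'$ be a lift of $f$. The map $f'$ intertwines the deck group with itself by an automorphism. Hence the pullbacks of $l$ and $\omega$ are right and left eigenvectors for $f'$, and every lift of a taken turn is crossed by some $f'(e)$. On real functions $\xi$ of the oriented edges of $X'$ with $\xi(\bar e)=-\xi(e)$, define
$$ (S\xi)(e)=\frac1{\lambda\, l(e)}\sum_{e'\text{ in }f'(e)}l(e')\xi(e'),\qquad
\|\xi\|^2=\sum_e\omega(e)l(e)\xi(e)^2. $$
The first sum runs over the successive oriented edges of $f'(e)$, and the second over the unoriented edges of $X'$. The operator $\lambda S$ is conjugate to the action of $f'$ on $1$-cochains.

The number $(S\xi)(e)$ is a weighted mean of $\xi$ along $f'(e)$. By the eigenvector equation for $\omega$, the difference $\|\xi\|^2-\|S\xi\|^2$ is the sum of the corresponding variances with weights $\omega(e)l(e)$. If $\bar d$ and $d'$ are consecutive edges of $f'(e)$, the two values of $\xi$ differ by $\xi(d)+\xi(d')$. Therefore
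$$ \|\xi\|^2-\|S\xi\|^2\ge c_1\,\mathcal E(\xi),\qquad
\mathcal E(\xi)=\sum_{\{d,d'\}}\big(\xi(d)+\xi(d')\big)^2, $$
where the sum runs over the lifts of taken turns. Here and below the constants are positive and independent of the cover.

Suppose a Whitehead graph contains an odd cycle $d_1,\dots,d_{2k+1}$. On each lift of this cycle, $2\xi(d_1)$ is the alternating sum of the numbers $\xi(d_i)+\xi(d_{i+1})$, with indices read cyclically. Hence the sum of $\xi^2$ over the lifts of $d_1$ is at most a constant times $\mathcal E(\xi)$. Every edge of $X$ is joined to the edge $d_1$ by a subpath of a fixed $f(e)$, and all turns of this subpath are taken. Summing differences along its lifts gives $\|\xi\|^2\le c_2\,\mathcal E(\xi)$. Thus $\|S\|^2\le1-c_1/c_2$ on every characteristic cover. As cohomology is a quotient of the space of cochains, we conclude that $\vr(f)<\lambda$.

Conversely, suppose all Whitehead graphs are bipartite. Choose $\sigma(d)=\pm1$ for each direction $d$ of $X$, with opposite values on the two directions of every taken turn. The numbers $-\sigma(e)\sigma(\bar e)$ form a cocycle with values in $\{\pm1\}$. Choose a finite characteristic cover on which it is the coboundary of a function $\kappa$ on the vertices. For a direction $d$ at a vertex $x$ of this cover, put $\xi(d)=\kappa(x)\sigma(d)$. Then $\xi(\bar e)=-\xi(e)$ and $\mathcal E(\xi)=0$. So $\xi$ is constant along each path $f'^n(e)$, and $S^n\xi$ takes only the values $\pm1$ for every $n$. It follows that $f'$ has spectral radius $\lambda$ on cochains. As in the proof of Lemma~\ref{lem:homology}, it has the same spectral radius on homology.
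\end{proof}

\subsection{An automorphism of rank three}

\begin{example}
Let $F=\langle a,b,c\rangle$ and let $\varphi$ be given by
$$ a\mapsto b,\qquad b\mapsto c,\qquad c\mapsto ab. $$
This is a train track map of the rose that preserves the orientations of the edges. Its stretch factor is the real root $1.324\ldots$ of $x^3-x-1$, which is already an eigenvalue on $H_1(F;\CC)$.

The inverse is $a\mapsto ca^{-1}$, $b\mapsto a$, $c\mapsto b$. Iterating the turn crossed by the image of $a$ gives
$$ \{\bar c,\bar a\}\mapsto\{\bar b,a\}\mapsto\{\bar a,c\}\mapsto\{a,b\}\mapsto\{c,a\}\mapsto\{b,c\}\mapsto\{a,b\}. $$
None of these turns is degenerate, so this is again a primitive train track map. Its eigenvalue is the real root $\lambda=1.465\ldots$ of $x^3-x^2-1$, while its spectral radius on $H_1(F;\CC)$ is only $1.150\ldots$. The Whitehead graph contains the triangle on $a,b,c$. Theorems~\ref{thm:main} and~\ref{thm:gap} give
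$$ 1.210\ldots=\sqrt\lambda\ \le\ \vr(\varphi^{-1})\ <\ \lambda=1.465\ldots. $$
Thus finite covers increase the spectral radius of $\varphi^{-1}$, but it stays a definite distance below the stretch factor.
\end{example}

\end{document}
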